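\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{setspace}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Kb}{\overline{K}}
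\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Sp}{\mathrm{Sp}}

\title{\textbf{Geometric Bombieri--Lang conjecture for finite covers of traceless abelian varieties in positive characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{spacing}{1.15}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety without isotrivial isogeny factors over a function field $K$ of characteristic $p>0$, and let $X$ be a variety finite over $A$. We prove that $X$ has only finitely many $K$-points outside its special set. No condition is imposed on the $p$-rank of $A$, the singularities of $X$ or the ramification. The proof also gives Vojta's inequality for rational points on blow-ups and on separable covers of $A$.
\end{abstract}

\section{Introduction}

Throughout, varieties are geometrically integral, $k$ is an algebraically closed field, and $K$ is a finitely generated transcendental extension of $k$. An abelian variety $A$ over $K$ is \emph{traceless} if $\mathrm{Hom}(A_0\otimes_k\Kb,A_{\Kb})=0$ for every abelian variety $A_0$ over $k$. A \emph{coset} is a translate of an abelian subvariety over an algebraic closure. The \emph{special set} $\Sp(X)$ of a projective variety $X$ over $K$ is the Zariski closure of the union of the images of all nonconstant rational maps from abelian varieties to $X_{\Kb}$.

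The Bombieri--Lang conjecture \cite{Lan86} predicts that only finitely many rational points lie outside the special set. Over a function field, one must also allow for points that come from varieties over $k$. We consider the varieties which are finite over a traceless abelian variety. For them no such allowance is needed, and the prediction is the following.

\begin{conjecture}[Bombieri--Lang]\label{conj}
If a projective variety $X$ over $K$ admits a finite morphism to a traceless abelian variety, then $X(K)\setminus\Sp(X)$ is finite.
\end{conjecture}

In characteristic $0$ this is a theorem of Xie and Yuan \cite{XY}, and Gao \cite{Gao} has since treated abelian varieties with arbitrary trace. Their proofs construct entire curves from sequences of rational points, so they do not apply in characteristic $p$. There, to our knowledge, the main known cases are these:
\begin{enumerate}
\item
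$X$ is a curve. See Samuel \cite{Sam66}.
\item
$X$ is a closed subvariety of the abelian variety. This is Hrushovski's Mordell--Lang theorem \cite{Hru96}. See also \cite{AV92} and \cite{Ros13}.
\end{enumerate}
In a related direction, Gillet and R\"ossler \cite{GR18} treat smooth varieties with ample cotangent bundle.

Our main result settles Conjecture \ref{conj} in positive characteristic. Taking $k=\Fb$, it applies to all global function fields.

\begin{theorem}\label{main}
Suppose that $\mathrm{char}\,k=p>0$. Let $A$ be a traceless abelian variety over $K$ and let $f:X\to A$ be a finite morphism from a projective variety. Then each irreducible component of the Zariski closure of $X(K)$ in $X_{\Kb}$ is the image of an abelian variety under a finite morphism. In particular, $X(K)\setminus\Sp(X)$ is finite.

If moreover $X(K)$ is Zariski dense, $X_{\Kb}$ is normal and $X\to f(X)$ is separable, then $X_{\Kb}$ is an abelian variety.
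\end{theorem}

We deduce it from two height inequalities. Here $h$ is an ample N\'eron--Tate height, and $h_Z$ is the height attached to a closed subscheme $Z$. The latter counts, with multiplicity, the intersections of a section with $Z$ (see Subsection \ref{ss:heights}).

\begin{theorem}\label{vojta}
Let $K$ be the function field of a curve over $k$, where $\mathrm{char}\,k=p>0$. Let $A$ be a traceless abelian variety over $K$ and let $\delta>0$.
\begin{enumerate}
\item
Let $Z\subseteq A$ be a closed subscheme of codimension at least $2$. Then
$$h_Z(y)\leq\delta h(y)+O(1)$$
for all $y\in A(K)$ outside a proper closed subset.
\item
Let $f:X\to A$ be a finite surjective separable morphism from a normal variety, and let $R\subseteq X$ be the locus where $f$ is not \'etale. Then
$$h_R(x)\leq\delta h(f(x))+O(1)$$
for all $x\in X(K)$ outside a proper closed subset.
\end{enumerate}
\end{theorem}

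Part (i) is the bound for generalized greatest common divisors which Silverman \cite{Sil05} derived, over number fields, from Vojta's conjecture for blow-ups. For bounds of this kind on a two-dimensional torus in characteristic $p$, see \cite{CZ13}.

\begin{remark}
The hypothesis on the trace cannot simply be dropped. A curve of genus at least $2$ over $\mathbb{F}_q$ has infinitely many points over its own function field. We do not treat abelian varieties with isotrivial factors.
\end{remark}

Let us explain the strategy. Our starting point is the method by which Yang \cite{Yan} proves the dynamical Mordell--Lang property for totally inseparable liftings of Frobenius. A high iterate of a totally inseparable map kills jets. The jets of points in its image therefore lie on a \emph{critical scheme}, which is finite over the ambient variety. If the critical schemes of a subvariety cover it at every order, then its points modulo a place have distinguished lifts, and the action of the Galois Frobenius on these lifts is known. Yang adapted this method from R\"ossler \cite{Ros13}, who worked with multiplication by $p$. It has roots in \cite{AV92} and \cite{BV96}.

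In those works the rational points lie \emph{on} the subvariety. We apply the method to sections which only \emph{meet} it. Put $Q=p^m$. Up to finitely many translations, every point of $A(K)$ comes from a $K^Q$-point of an isogenous abelian variety $M$ defined over $K^Q$. This has two consequences.

First, a contact of order greater than $Q$ with a subvariety forces a contact with its critical scheme. By induction on the dimension, we find that contacts of high order contribute little to the height.

Second, any contact which can be expressed over $K^Q$ has order comparable to $Q$ or larger, so there are few such contacts. We express in this way a contact with a subscheme of codimension $2$, using an auxiliary hypersurface of degree about $\sqrt Q$. We do the same for a contact with the ramification locus, by descending the cover to $M$. This step does not distinguish between tame and wild ramification.

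The overall plan is to neglect codimension $2$ and then to neglect the ramification divisor. It is modelled on the work of Yamanoi \cite{Yam04} and of Noguchi, Winkelmann and Yamanoi \cite{NWY07} on entire curves. To conclude, we need to know that the ramification divisor is big when the branch divisor is ample. In characteristic $0$ this follows from Kawamata's structure theorem \cite{Kaw81}. We give a direct proof in any characteristic.

~

Section 2 collects the results that we quote and constructs $M$. Section 3 introduces the critical schemes and bounds the contacts of high order. Theorem \ref{vojta} is proved in Section 4. Section 5 contains the proof of Theorem \ref{main}, some corollaries and an example.

\section{Preparations}

From now on $\mathrm{char}\,k=p>0$, and we fix an odd prime $\ell\neq p$.

\subsection{Traceless abelian varieties}

Being traceless is preserved by isogenies, products, abelian subvarieties, quotients and finite extensions of $K$. By the Lang--N\'eron theorem, if $A$ is traceless then $A(K)$ is finitely generated and has finitely many points of bounded ample height. By Chow's theorem, a purely inseparable extension of the ground field creates no new homomorphisms of abelian varieties. Both theorems are proved in \cite{Con06}.

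We also use the two results below. The first is the traceless case of \cite[Theorem 1.1]{Hru96}.

\begin{theorem}[Hrushovski]\label{ML}
Let $A$ be traceless. An irreducible closed subset of $A_{\Kb}$ in which the points of $A(K)$ are Zariski dense is a coset.
\end{theorem}

\begin{theorem}[Pink--R\"ossler]\label{PR}
Let $G$ be an abelian variety over an algebraically closed field of characteristic $p$, which receives no nonzero homomorphism from an abelian variety defined over $\Fb$. Let $\psi:G\to G$ be an isogeny such that $\psi^s-1$ is an isogeny for all $s\geq1$. Then every irreducible closed subset $Y$ with $\psi(Y)=Y$ is a coset.
\end{theorem}

This is a special case of \cite[Theorem 3.1]{PR04}. That theorem writes $Y$, modulo its reduced stabilizer and up to translation, as a sum of subvarieties of factors on which a power of $\psi$ is either the identity or a Frobenius over a finite field. Our hypotheses exclude nonzero factors of both kinds.

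The next criterion lets us keep the trace equal to zero when we change the base.

\begin{lemma}\label{crit-trace}
Suppose that all $\ell$-torsion points of $A$ are $K$-rational. Then $A$ is traceless if and only if, for some $r$, the group $A(K)$ has no point of order $\ell^r$.
\end{lemma}

\begin{proof}
Necessity follows from the Lang--N\'eron theorem. Conversely, let $B\subseteq A_{\Kb}$ be the sum of the images of all abelian varieties defined over $k$. The absolute Galois group of $K$ preserves $T_\ell B$. It acts there through a finite quotient, and trivially modulo $\ell$. As $\ell$ is odd, it acts trivially. Thus $B[\ell^\infty]\subseteq A(K)$, which forces $B=0$.
\end{proof}

\subsection{Heights of closed subschemes}\label{ss:heights}

\emph{Until the end of Section 4, $K=k(C)$ for a smooth projective curve $C$, and $A$ is a traceless abelian variety of dimension $g\geq1$ over $K$.} We identify the closed points $v$ of $C$ with the normalized valuations of $K$. Let $L$ be the pullback of the Poincar\'e bundle along the graph of a polarization of $A$. It is symmetric and ample. We take $h$ to be its N\'eron--Tate height. Theorem \ref{vojta} does not depend on this choice.

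Let $Z$ be a closed subscheme of a projective $K$-variety $X$. Choose a projective model of $X$ over $C$ and a closed subscheme $\cZ$ of it extending $Z$. A point $x\in X(K)\setminus Z$ extends to a section, and we let $\lambda_{Z,v}(x)$ be the length of $x^{-1}(\cZ)$ at $v$.

The symbol $c_v$ will denote constants which do not depend on the point and vanish for almost all $v$. Up to such constants, $\lambda_{Z,v}$ is independent of the choices and has the following properties \cite{Sil87}.
\begin{enumerate}
\item
It is compatible with pullback, increasing in $Z$, and additive for products of ideals. In particular, $\lambda_{Z,v}$ is bounded by a multiple of $\lambda_{Z',v}$ if $\mathrm{Supp}\,Z\subseteq\mathrm{Supp}\,Z'$.
\item
If $Z$ is cut out in $X\subseteq\mathbb{P}^N$ by forms $\varphi_1,\dots,\varphi_r$, then $\lambda_{Z,v}(x)=\min_j v(\varphi_j(x))$. Here the coordinates of $x$ are scaled to have minimal valuation $0$.
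\end{enumerate}
We put
$$h_Z=\sum_v\lambda_{Z,v},\qquad N_Z=\#\{v\mid\lambda_{Z,v}>0\},\qquad E_{Z,n}=\sum_v\max\{\lambda_{Z,v}-n,0\}.$$
Clearly
\begin{equation}\label{split}
h_Z\leq nN_Z+E_{Z,n}.
\end{equation}
If $Z$ is an effective Cartier divisor, then $h_Z$ is a Weil height for $\cO(Z)$. Hence for any closed subscheme $Z\subsetneq A$ there is a constant $c$ with $h_Z\leq ch+O(1)$ outside a proper closed subset.

\subsection{Weil restriction along Frobenius}

Let $m\geq1$ and $Q=p^m$. Fix a separating element $t$ of $K/k$. Then $1,t,\dots,t^{Q-1}$ is a basis of $K$ over its subfield $K^Q$. Let $\mathfrak{R}_m$ be the Weil restriction of $A$ from $K$ to $K^Q$ \cite[7.6]{BLR90}. It is an algebraic group with $\mathfrak{R}_m(T)=A(T\otimes_{K^Q}K)$ for every $K^Q$-scheme $T$. For a field $\Omega\supseteq K$ we write
$$\Omega_m=\Omega\otimes_{K^Q}K=\Omega[\varepsilon]/(\varepsilon^Q),\qquad\varepsilon=1\otimes t-t\otimes1,$$
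and we view $\Omega_m$ as a $K$-algebra through the \emph{second} factor. Thus $\mathfrak{R}_m\otimes K$ is the jet scheme of $A$ of order $Q-1$.

We have $[p^m]=V^m\circ F^m$, where $F^m:A\to A^{(Q)}$ is the iterated relative Frobenius and $V^m$ is the iterated Verschiebung. The variety $A^{(Q)}$ has a natural model $A'_m$ over $K^Q$, and $F^m(A(K))=A'_m(K^Q)$. By adjunction, $V^m$ gives a homomorphism $A'_m\to\mathfrak{R}_m$.

\begin{definition}
We let $M=M_m\subseteq\mathfrak{R}_m$ be the image of this homomorphism. It is an abelian variety over $K^Q$. We let $e=e_m:M_K\to A$ be the homomorphism adjoint to the inclusion. For $\gamma\in A(K)$ we put $\mu_\gamma=\gamma+e:M_K\to A$.
\end{definition}

Since $V^m$ factors through $e$, the map $e$ is an isogeny and $e(M(K^Q))\supseteq p^mA(K)$. So $A(K)$ is covered by finitely many of the sets $\mu_\gamma(M(K^Q))$, and we can prove inequalities on each of them separately. If $y=\mu_\gamma(z)$, then
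\begin{equation}\label{hcomp}
h_{e^*L}(z)=h(y-\gamma)+O(1)\leq2h(y)+O(1).
\end{equation}

\begin{lemma}\label{M}
\begin{enumerate}
\item
The line bundle $e^*L$ descends to a line bundle $L_M$ on $M$.
\item
The degree $d_m$ of $e_m$ tends to infinity with $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bundle $e^*L$ is the pullback of the Poincar\'e bundle along the graph of the induced polarization of $M_K$. This polarization is defined over $K^Q$ by Chow's theorem.

(ii) The map $V^{m+1}$ is the composite of $V^m$ with an isogeny $A^{(pQ)}\to A^{(Q)}$ defined over $K^Q$. Hence the homomorphism $M_{m+1}\otimes K^Q\to\mathfrak{R}_m$ adjoint to $e_{m+1}$ has image $M_m$. So $e_{m+1}$ factors through $e_m$. If the degrees are bounded, then $M_m\otimes K$ is one and the same abelian variety $B$ for all large $m$.

Choose a polarization of $B$. Choose also a full level structure of large level prime to $p$, over a finite separable extension $K_1$ of $K$. Both descend to $M_m\otimes K_1^Q$, because $K_1/K_1^Q$ is purely inseparable. The corresponding point of the fine moduli scheme \cite[Theorem 7.9]{MFK94} is therefore defined over $\bigcap_mK_1^{p^m}=k$. Thus $B_{K_1}$ comes from $k$. This is impossible, since $B$ is isogenous to $A$.
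\end{proof}

\section{Critical schemes}

In this section we show that contacts of high order make a small contribution to $h_Z$.

\subsection{Definition of critical schemes}

\begin{definition}
Let $Z\subseteq A$ be a closed subscheme and $\gamma\in A(K)$. The critical scheme $\Crit^m(Z,\gamma)$ is the closed subscheme of $M$ whose $T$-points are those $z:T\to M$ for which $\mu_\gamma\circ z_K:T_K\to A$ factors through $Z$.
\end{definition}

It has explicit equations. Embed $M$ in a projective space over $K^Q$, and let $\varphi_1,\dots,\varphi_r$ be forms over $K$ which cut out $\mu_\gamma^{-1}(Z)$. Write $\varphi_j=\sum_{i<Q}t^i\varphi_{ji}$ with $\varphi_{ji}$ defined over $K^Q$. Then the $\varphi_{ji}$ cut out $\Crit^m(Z,\gamma)$.

\begin{lemma}\label{local}
Put $Y=\Crit^m(Z,\gamma)_K$. For every $z\in M(K^Q)$ with $\mu_\gamma(z)\notin Z$ and every $v$, we have
$$\lambda_{Z,v}(\mu_\gamma(z))\leq\lambda_{Y,v}(z)+Q+c_v.$$
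\end{lemma}

\begin{proof}
We can scale the coordinates of $z$ inside $K^Q$. By the equations above, it is enough to prove that
$$v\Big(\sum_{i<Q}a_it^i\Big)\leq\min_iv(a_i)+Q+c_v\qquad\text{for }a_i\in K^Q.$$
Let $\pi$ be a uniformizer at $v$ and write $\sum a_it^i=\sum_{i<Q}b_i\pi^i$ with $b_i\in K^Q$. The nonzero terms $b_i\pi^i$ have distinct valuations modulo $Q$. So the sum has valuation at most $\min v(b_i)+Q$. The $a_i$ are obtained from the $b_i$ by a fixed matrix, whence $\min v(b_i)\leq\min v(a_i)+c_v$. For almost all $v$ we may take $\pi=t-t(v)$. The matrix then has entries in $k$, and $c_v=0$.
\end{proof}

\subsection{Lifting and the Galois Frobenius}

The argument in this subsection follows \cite[Subsection 3.2 and Section 4]{Yan} and \cite{Ros13}. The difference is that $W$ need not contain any rational points.

\begin{proposition}\label{lift}
Suppose that the $\ell$-torsion of $A$ is $K$-rational. Let $W\subseteq A$ be a closed subvariety which is not a coset. Then there is an $m$ such that $\mu_\gamma(\Crit^m(W,\gamma)_K)\neq W$ for all $\gamma\in A(K)$.
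\end{proposition}

\begin{proof}
\emph{Step 1: a compatible sequence of translations.} Let $\Omega$ be an algebraic closure of $K(W)$ and let $w\in W(\Omega)$ be the generic point. Let $T_m\subseteq A(K)/p^mA(K)$ be the set of classes $\gamma$ such that $w$ lifts to a point of
$$W(\Omega_m)\cap\big(\gamma+p^mA(\Omega_m)\big).$$
Suppose that $\Crit^m(W,\gamma)_K$ maps onto $W$, and choose an $\Omega$-point $\zeta$ of it above $w$. Then $\mu_\gamma\circ\zeta_K$ is such a lift, because $M(\Omega)$ is divisible. So $\gamma\in T_m$.

Assume that the proposition is false. The sets $T_m$ are then nonempty and finite, and they form an inverse system. We obtain $\gamma_m\in A(K)$, with class in $T_m$, such that $\gamma_{m+1}-\gamma_m\in p^mA(K)$ for all $m$.

\emph{Step 2: spreading out.} Choose an integral affine scheme $S$ of finite type over $\mathbb{F}_p$, with function field contained in $k$, and models of our data over it. An open part of $C$ becomes a smooth curve $\cC\to S$ with geometrically integral fibers, on which $t$ is an \'etale coordinate. The variety $A$ becomes an abelian scheme $\cA\to\cC$, and $W$ becomes an integral closed subscheme $\cW\subseteq\cA$. We may arrange the following.
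\begin{enumerate}
\item
Every element of the finitely generated group $A(K)$ comes from a section of $\cA$.
\item
$\cW$ is flat over $\cC$, and its fibers are geometrically integral and are not cosets. Note that $W$ is a coset if and only if $\dim(W-W)=\dim W$.
\item
For each $s\in S(\Fb)$, the generic fiber of $\cA$ over the curve $\cC_s$ is traceless with respect to $\Fb$.
\end{enumerate}
For (iii), take $r$ as in Lemma \ref{crit-trace}. The points of order $\ell^r$ form a finite \'etale cover of an open part of $C$ with no component of degree $1$. We choose $S$ so that these components have models with geometrically irreducible fibers over $S$. Then Lemma \ref{crit-trace} applies over each $\cC_s$.

\emph{Step 3: lifting closed points.} A point $u$ of $\cC$ with values in a ring extends uniquely to an arc $\hat u$ over $S$ on which $t=t(u)+\varepsilon$. Let $z$ be a geometric point of $\cA$ above $u$, and lift it to a point $\tilde z$ above $\hat u$ modulo $\varepsilon^Q$. The point $p^m\tilde z$ depends only on $z$, since $[p^m]$ factors through $F^m$.

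Consider the set of $z$ for which $\gamma_m+p^m\tilde z$ lies in $\cW$. It is closed in $\cA$. Indeed, by smoothness we can lift the universal point on each affine open subset of $\cA$, and the condition is then the vanishing of finitely many coefficients. The image of this set under the finite map $\gamma_m+[p^m]$ is closed. By Step 1 the image contains the generic point of $\cW$, so it contains $\cW$.

Now fix $u\in\cC(\mathbb{F}_q)$ for some finite field $\mathbb{F}_q$. Pull everything back along $\hat u$ to $\mathbb{F}_q[[\varepsilon]]$. Put $O=\Fb[[\varepsilon]]$ and $O_m=O/(\varepsilon^{p^m})$. Let $P\in\cW_u(\Fb)$. By what we have just shown, the set of lifts of $P$ to
$$\cW(O_m)\cap\big(\gamma_m+p^m\cA(O_m)\big)$$
is nonempty. It is finite, because such a lift is determined by a solution $z$ of $\gamma_m(u)+p^mz=P$. Taking an element of the inverse limit, we get a lift $\widetilde P\in\cW(O)$.

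The points $\widetilde P$ are Zariski dense in the generic fiber $W'$ of $\cW_O$. Indeed, their closure is flat over $O$ and contains the special fiber, so its generic fiber has dimension $\dim W$.

\emph{Step 4: the action of Frobenius.} The closed subsets $\gamma_m+p^m\cA(\mathbb{F}_q[[\varepsilon]])$ of the compact group $\cA(\mathbb{F}_q[[\varepsilon]])$ are nested. Let $b$ lie in all of them. Let $\sigma$ be the automorphism of $O$ which raises the coefficients to the $q$th power. Let $\chi\in\mathbb{Z}[T]$ be the characteristic polynomial of the Frobenius of $\cA_u$.

The operator $\chi(\sigma)$ maps $\cA(O_m)$ into the kernel of reduction, and this kernel is killed by $p^m$. The image of $\widetilde P-b$ in $\cA(O_m)$ is divisible by $p^m$ for every $m$. Therefore
$$\chi(\sigma)(\widetilde P-b)=0.$$

Let $G$ be the $2g$th power of the geometric generic fiber of $\cA_O$. Let $\psi$ be the isogeny of $G$ given by the companion matrix of $\chi$. The set
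$$\{(x,\sigma x,\dots,\sigma^{2g-1}x)\mid x\in\cW(O)-b,\ \chi(\sigma)x=0\}$$
is mapped onto itself by $\psi$. So $\psi$ permutes the irreducible components of its closure. By Step 3, one component $Y$ projects onto $W'-b$, and $\psi^a(Y)=Y$ for some $a\geq1$. The roots of $\chi$ have absolute value $\sqrt q$. Together with (iii), this allows us to apply Theorem \ref{PR} to $\psi^a$. Hence $Y$ is a coset, and so is $W'$. This contradicts (ii).
\end{proof}

\subsection{Application to contacts of high order}

\begin{proposition}\label{excess}
Let $Z\subsetneq A$ be a closed subscheme and let $\delta>0$. There is an $n$ such that $E_{Z,n}(y)\leq\delta h(y)+O(1)$ for all $y\in A(K)$ outside a proper closed subset.
\end{proposition}

\begin{proof}
We use induction on $\dim Z$, for all $K$ and $A$ at once. The empty case is trivial. A finite extension of $K$ multiplies $h$ by its degree and multiplies local intersection numbers by ramification indices. So we are free to make such extensions. We may thus assume that the $\ell$-torsion is rational and that the reduced components $W_1,\dots,W_r$ of $Z$ are geometrically integral. For some integer $a$ we have $\lambda_{Z,v}\leq a\sum_i\lambda_{W_i,v}+c_v$, and hence $E_{Z,arn}\leq a\sum_iE_{W_i,n}+O(1)$. So we may assume that $Z=W$ is a subvariety.

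\emph{Case 1: $W$ is not a coset.} Take $m$ as in Proposition \ref{lift}. Let $W_0$ be the union of the sets $\mu_\gamma(\Crit^m(W,\gamma)_K)$, where $\gamma$ runs over representatives of $A(K)/p^mA(K)$. It is a proper closed subset of $W$. By Lemma \ref{local}, there is an integer $a$ with
$$\lambda_{W,v}(y)\leq a\lambda_{W_0,v}(y)+Q+c_v$$
for all $y\in A(K)\setminus W$. Thus $E_{W,an+Q}\leq aE_{W_0,n}+O(1)$, and the induction hypothesis applies.

\emph{Case 2: $W$ is a coset.} After a finite extension, $W$ is the preimage of a rational point in a nonzero quotient of $A$. The height on the quotient is bounded by a multiple of $h$. So we may assume that $W$ is a rational point.

Fix an integer $r>2/\delta$. By Lemma \ref{M} we can choose $m$ with $d_m>r^g$. Let $y=\mu_\gamma(z)$ with $z\in M(K^Q)$. Since $M$ is a closed subscheme of $\mathfrak{R}_m$, the scheme $\Crit^m(W,\gamma)$ is either empty or a single reduced rational point $\zeta$. If it is empty, then $E_{W,Q}(y)=O(1)$ by Lemma \ref{local}.

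Otherwise, note that $\dim H^0(M_K,e^*L)\geq d_m>r^g$. So some nonzero section $s$ of $e^*L$ vanishes to order at least $r$ at $\zeta$. If $s(z)\neq0$, then Lemma \ref{local} and \eqref{hcomp} give
$$E_{W,Q}(y)\leq h_{\{\zeta\}}(z)+O(1)\leq\frac1rh_{e^*L}(z)+O(1)\leq\frac2rh(y)+O(1).$$
Only finitely many $\gamma$ are needed, so we can take $n=Q$.
\end{proof}

\section{The proof of Theorem \ref{vojta}}

In view of \eqref{split} and Proposition \ref{excess}, it remains to count places without multiplicity. We write $C'$ for the curve with function field $K^Q$. The map $C\to C'$ is a homeomorphism, and it has ramification index $Q$ everywhere.

\subsection{Subschemes of codimension two}

\begin{proposition}\label{codim2}
Let $Z\subseteq A$ have codimension at least $2$ and let $\delta>0$. Then $N_Z(y)\leq\delta h(y)+O(1)$ for all $y\in A(K)$ outside a proper closed subset.
\end{proposition}

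\begin{proof}
By Serre vanishing in the family parametrized by $\mathrm{Pic}^0$, there are constants $c$ and $j_0$ such that
$$\dim H^0(Z_{\Kb},L^j\otimes P)\leq cj^{g-2}\qquad\text{for all }j\geq j_0\text{ and }P\in\mathrm{Pic}^0(A_{\Kb}).$$
Fix $m$ and $\gamma$. The vector bundle $e_*\cO$ has rank $d_m$ and is invariant under translations. Over $\Kb$ it is therefore a successive extension of elements of $\mathrm{Pic}^0$ \cite[Theorem 4.17]{Muk78}. A translation also changes $L^j$ by an element of $\mathrm{Pic}^0$. Hence
$$\dim_KH^0(\mu_\gamma^{-1}(Z),e^*L^j)=\dim_KH^0(Z-\gamma,L^j\otimes e_*\cO)\leq d_mcj^{g-2}.$$

Consider the $K^Q$-linear restriction map
$$H^0(M,L_M^j)\longrightarrow H^0(\mu_\gamma^{-1}(Z),e^*L^j).$$
Over $K^Q$, the source has dimension at least $d_mj^g$ and the target has dimension at most $Qd_mcj^{g-2}$. Let $j$ be the least integer with $j\geq j_0$ and $j^2>cQ$. Then the kernel contains a nonzero section. Let $H$ be its divisor.

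Let $y=\mu_\gamma(z)$ with $z\in M(K^Q)\setminus H$. We have $\lambda_{Z,v}(y)\leq\lambda_{H,v}(z)+c_v$. Both $H$ and $z$ are defined over $K^Q$. So if we use a model over $C'$, then every $\lambda_{H,v}(z)$ is a multiple of $Q$. By \eqref{hcomp},
$$QN_Z(y)\leq h_H(z)+O(1)\leq2jh(y)+O(1).$$
The integer $j$ does not depend on $\gamma$, and $j/Q\to0$ as $m\to\infty$. The proposition follows.
\end{proof}

\subsection{The ramification locus}

\begin{proposition}\label{ram}
Let $f:X\to A$ and $R$ be as in Theorem \ref{vojta}(ii) and let $\delta>0$. Then $N_R(x)\leq\delta h(f(x))+O(1)$ for all $x\in X(K)$ outside a proper closed subset.
\end{proposition}

\begin{proof}
Put $d=\deg f$ and $A^\circ=A\setminus f(R)$. We will remove finitely many points from $C$ without changing notation. This changes $N_R$ by $O(1)$.

Extend $A$ to an abelian scheme $\cA$ over $C$, and let $\cX$ be the normalization of $\cA$ in $K(X)$. Inside $\cX\times_\cA\cX$, intersect the diagonal with the reduced closure of its complement. Let $\cD\subseteq\cA$ be the scheme-theoretic image of this intersection. Its generic fiber $D$ does not meet $A^\circ$. The scheme $\cD$ has the following property.
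\begin{itemize}
\item[$(*)$]
If two distinct points of $\cX$ with values in a valuation ring have the same image $y$ in $\cA$ and agree modulo an element $\pi$, then $y$ factors through $\cD$ modulo $\pi$.
\end{itemize}

\emph{Step 1: descending the cover.} Fix $m$ and $\gamma$. Let $Y=X\times_{A,\mu_\gamma}M_K$, and let $Y^\circ$ be its part above $A^\circ$. The map $M_K\to M$ is a finite universal homeomorphism. So there is a finite \'etale cover $X_0^\circ$ of an open subset of $M$ with $X_0^\circ\otimes K=Y^\circ$ \cite[IX, 4.10]{SGA1}.

After shrinking $C$, we may extend $M$ to an abelian scheme $\cM$ over $C'$, and $\mu_\gamma$ to a finite morphism $\cM_C\to\cA$. Let $\cX_0$ be the normalization of $\cM$ in $X_0^\circ$. Let $\widetilde\cY$ be the normalization of $\cM_C$ in $Y^\circ$. There are natural finite morphisms
$$\cX_0\times_{C'}C\ \xleftarrow{\ \alpha\ }\ \widetilde\cY\ \xrightarrow{\ \beta\ }\ \cX\times_\cA\cM_C.$$
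The morphism $\alpha$ is birational on each component. So it is an isomorphism above the locus where $\cX_0$ is smooth over $C'$.

We claim that $\beta$ is injective on geometric points. After shrinking $C$ again, $\cM_C\to\cA$ factors as a radicial morphism $\cM_C\to\cA_1$ followed by an \'etale morphism $\cA_1\to\cA$. The scheme $\cX\times_\cA\cA_1$ is normal, and $\widetilde\cY$ is its normalization in a purely inseparable extension of each of its function fields. Hence $\widetilde\cY\to\cX\times_\cA\cA_1$ is radicial. It factors through $\beta$, which proves the claim.

Let $\cZ\subseteq\cA$ be the union of two closed sets. The first is the locus over which $\cX$ is not flat. The second is the image of the non-regular locus of $\cX_0$, where we identify $\cM$ and $\cM_C$ as topological spaces. Both have codimension at least $2$. Shrinking $C$, we may assume that $\cZ$ is the closure of its generic fiber $Z$.

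\emph{Step 2: a dichotomy.} Let $x\in X(K)$. Suppose that $y=f(x)$ lies in $A^\circ\setminus Z$ and that $y=\mu_\gamma(z)$ with $z\in M(K^Q)$. We claim that
\begin{equation}\label{dich}
\lambda_{R,v}(x)>0\quad\Longrightarrow\quad\lambda_{Z,v}(y)>0\ \text{ or }\ \lambda_{D,v}(y)\geq Q/d.
\end{equation}
Assume that $\lambda_{R,v}(x)>0$ and $y(v)\notin\cZ$. Extend $v$ to $\Kb$, and let $\overline O$ be its valuation ring. The pullback of $\cX$ along $y$ is finite and flat over $\overline O$, with \'etale generic fiber. It is not \'etale at $x(v)$. Hence there is a point $x'\neq x$ in $\cX(\overline O)$ above $y$ with the same reduction as $x$.

The points $(x,z)$ and $(x',z)$ of $Y^\circ$ extend to $\overline O$-points of $\widetilde\cY$. These have the same reduction, because $\beta$ is injective. Their images $x_0$ and $x_0'$ in $\cX_0$ therefore have the same reduction as well.

Both $x_0$ and $x_0'$ lie in the fiber of $X_0^\circ$ above $z$, which is \'etale of degree $d$ over $K^Q$. The point $x_0$ is $K$-rational and $K/K^Q$ is purely inseparable, so $x_0$ is $K^Q$-rational. The point $x_0'$ is defined over an extension of $K^Q$ of degree at most $d$. A uniformizer $\pi$ of this extension at $v$ satisfies $v(\pi)\geq Q/d$. Since the residue field is $k$, the points $x_0$ and $x_0'$ agree modulo $\pi$.

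As $y(v)\notin\cZ$, the scheme $\cX_0$ is regular at $x_0(v)$. A regular point through which a section passes is a smooth point of $\cX_0\to C'$ \cite[3.1, Proposition 2]{BLR90}. So $\alpha$ is invertible near this point. Applying $\beta\circ\alpha^{-1}$, we see that $x$ and $x'$ agree modulo $\pi$. Now $(*)$ gives \eqref{dich}.

\emph{Step 3: counting.} By \eqref{dich},
$$N_R(x)\leq N_Z(y)+\frac dQh_D(y)+O(1).$$
The scheme $D$ does not depend on $m$ or $\gamma$, and $h_D\leq ch+O(1)$ outside a proper closed subset. First choose $m$ with $cd/Q\leq\delta/2$. Then apply Proposition \ref{codim2}, with $\delta/2$, to the schemes $Z$ attached to the finitely many $\gamma$ that are needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vojta}]
For (i), apply Proposition \ref{excess} with $\delta/2$ to obtain $n\geq1$. Then apply Proposition \ref{codim2} with $\delta/(2n)$ and use \eqref{split}.

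For (ii), we have $\lambda_{R,v}(x)\leq\lambda_{f(R),v}(f(x))+c_v$. Therefore
$$h_R(x)\leq nN_R(x)+E_{f(R),n}(f(x))+O(1).$$
We conclude in the same way, using Proposition \ref{ram} in place of Proposition \ref{codim2}.
\end{proof}

\section{The proof of Theorem \ref{main}}

We first bound the height of a point in terms of its intersections with the ramification locus.

\subsection{Positivity of the ramification locus}

\begin{proposition}\label{big}
Let $f:X\to A$ be a finite surjective separable morphism from a normal variety to a nonzero abelian variety over an algebraically closed field $\kappa$. Let $R$ be its non-\'etale locus and $U=X\setminus R$. Suppose that $f(R)$ is an ample divisor. Then there is an ample line bundle $H$ on $A$ such that $f^*H^{-1}$ has a nonzero section on $U$.
\end{proposition}

\begin{proof}
By purity, $R$ is a divisor. Put $\cF=f_*\cO_X(bR)$. Then $c_1(\cF)=c_1(f_*\cO_X)+bf_*R$, and we fix $b$ so large that this class is ample.

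Let $\eta$ be a geometric generic point of $A$. There is a smooth projective curve $\Gamma\subseteq A$ over $\kappa$ such that $f^{-1}(\eta+\Gamma)$ is irreducible. If $\dim A=1$, take $\Gamma=A$. Otherwise apply Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou83} to the morphism $x\mapsto f(x)-\eta$. It gives a dense open set of suitable linear sections over the field of definition of $\eta$, and this set contains $\kappa$-points. Translating $\Gamma$, we may assume that $0\in\Gamma$.

Let $a:A\times\Gamma\to A$ be the addition, and put
$$\cG_N=a^*\cF\otimes\mathrm{pr}_2^*\cO_\Gamma(N[0]),\qquad\cV_N=\mathrm{pr}_{1*}\cG_N.$$
These sheaves are torsion-free. By Serre vanishing, restriction to $A\times\{0\}$ gives exact sequences
$$0\to\cV_N\to\cV_{N+1}\to\cF\to0$$
for all large $N$. Thus each increase of $N$ adds $c_1(\cF)$ to $c_1(\cV_N)$. We fix $N$ such that $H=\det\cV_N$ is ample.

Let $\varepsilon$ be a local parameter of $\Gamma$ at $0$. Since $f$ is \'etale on $U$, the map $(x,\gamma)\mapsto f(x)+\gamma$ lifts uniquely to a map from the formal neighborhood of $U\times\{0\}$ in $U\times\Gamma$ to $U$ which extends the identity. On $U$ we have $\cO_X(bR)=\cO_U$. Expanding sections along this lift gives an $\cO_U$-linear map
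$$f^*\cV_N|_U\longrightarrow\varepsilon^{-N}\cO_U[[\varepsilon]].$$

This map is injective at the generic point $\xi$ of $X$. Indeed, the fiber of $f^*\cV_N$ at $\xi$ is a space of rational functions on the curve $f^{-1}(f(\xi)+\Gamma)$ over $\kappa(X)$. This curve is irreducible and generically \'etale over $\Gamma$. So its rational functions form a field, and their expansion at the point $\xi$ is injective.

Let $r$ be the rank of $\cV_N$. Some $r$ coefficients of the expansion then give a map $f^*\cV_N|_U\to\cO_U^r$ which is generically an isomorphism. Its determinant is a nonzero map $f^*H\to\cO_U$, defined outside a subset of codimension at least $2$. It extends to $U$ by normality.
\end{proof}

\subsection{Covers with dense rational points}

We now allow $K$ to have any positive transcendence degree over $k$. We will make finite extensions of $K$ freely, so that the objects we construct over $\Kb$ are defined over $K$.

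\begin{proposition}\label{etale}
Let $A$ be traceless and let $f:X\to A$ be finite, surjective and separable, with $X_{\Kb}$ normal. If $X(K)$ is Zariski dense, then $f$ is \'etale.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a curve.} We may assume that the $\ell$-torsion is rational. Take $r$ as in Lemma \ref{crit-trace}. Choose a smooth quasi-projective model $S$ of $K/k$ over which the points of order $\ell^r$ form a finite \'etale cover. No component of this cover has degree $1$.

If $\dim S>1$, let $C$ be the generic linear section of $S$ of dimension $1$. We view it over the algebraic closure $k'$ of the function field of the relevant Grassmannian. By Bertini's theorem, each component of the cover remains irreducible over $C$. So $A$ is traceless over $k'(C)\supseteq K$ with respect to $k'$, by Lemma \ref{crit-trace}. Replacing $K/k$ by $k'(C)/k'$, we may assume that $K$ has transcendence degree $1$.

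We proceed by induction on $\dim A$. The case $A=0$ is trivial. Suppose that $f$ is not \'etale. By purity, $D=f(R)$ is a nonzero divisor. Let $B$ be the reduced identity component of its stabilizer.

\emph{Step 2: the case $B=0$.} Here $D$ is ample \cite[\S6]{Mum70}. Let $H$ and $s\in H^0(U,f^*H^{-1})$ be given by Proposition \ref{big}. For some $a$, the product of $s$ with the $a$th power of the ideal of $R$ is regular on $X$. So for $x\in U(K)$ with $s(x)\neq0$, the order of $s(x)$ at $v$ is at least $-a\lambda_{R,v}(x)-c_v$. Summing over $v$ gives
$$h_H(f(x))\leq ah_R(x)+O(1).$$
By Theorem \ref{vojta}(ii) with $\delta$ small, $h(f(x))$ is bounded outside a proper closed subset of $X$. There are only finitely many such points $f(x)$, and $f$ is finite. This contradicts the density of $X(K)$.

\emph{Step 3: the case $B\neq0$.} Choose an abelian subvariety $A'$ complementary to $B$ up to isogeny. Put $n=(\deg f)!$ and consider the isogeny
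$$\phi:A'\times B\to A,\qquad(a,b)\mapsto a+nb.$$
The group $\phi((A'\times B)(K))$ has finite index in $A(K)$. After composing $f$ with a translation, we may assume that it contains $f(x)$ for a Zariski dense set of $x\in X(K)$. This does not change $B$.

We have $\phi^{-1}(A\setminus D)=V\times B$ with $V=A'\setminus D$. Since $B$ is proper, the geometric fundamental group of $V\times B$ is $\pi_1(V)\times\pi_1(B)$ \cite[X, 1.7]{SGA1}. The map $[n]$ acts on $\pi_1(B)$ as multiplication by $n$, and $n$ kills every permutation of the sheets. So $\pi_1(B)$ acts trivially on the pullback of $X$ to $V\times B$. This pullback is therefore the product of $B$ with a finite \'etale cover of $V$.

Our dense set of points lifts to the pullback. Hence some component of the cover of $V$ has dense rational points. Let $X'$ be the normalization of $A'$ in this component. By induction $X'\to A'$ is \'etale, so $X'$ is an abelian variety by the Serre--Lang theorem \cite[\S18]{Mum70}.

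For a suitable origin, $X'\times B\to A$ is an isogeny, and its function field contains that of $X$. The function field of $X$ is separable over that of $A$, so it lies in the function field of the \'etale part of this isogeny. Thus $f$ is \'etale, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be an irreducible component of the closure of $X(K)$ in $X_{\Kb}$. By Theorem \ref{ML}, $f(Y)$ is a coset. After a translation and a change of $A$, we may assume that $f(Y)=A_{\Kb}$.

Let $Y^\nu$ be the normalization of $Y$. Let $Y_s$ be the normalization of $A_{\Kb}$ in the maximal separable subextension of $\Kb(Y)/\Kb(A)$. After a finite extension of $K$, both are defined over $K$ and have dense rational points. By Proposition \ref{etale} and the Serre--Lang theorem, $Y_s$ is an abelian variety. This proves the last assertion of the theorem, since in that case $X_{\Kb}=Y_s$.

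In general, $\Kb(Y)\subseteq\Kb(Y_s)^{1/p^r}$ for some $r$. The larger field is the function field of a Frobenius twist $B$ of $Y_s$, which is again an abelian variety. By normality we obtain finite surjective morphisms $B\to Y^\nu\to Y$. In particular, $Y$ is either a point or is contained in $\Sp(X)$.
\end{proof}

\subsection{Some corollaries and an example}

\begin{corollary}\label{gentype}
Let $X$ be a smooth projective variety of general type and positive dimension over $K$. Suppose that it has a morphism to a traceless abelian variety which is generically finite and separable onto its image. Then $X(K)$ is not Zariski dense.
\end{corollary}

\begin{proof}
Otherwise, apply the last assertion of Theorem \ref{main} to the Stein factorization. It shows that $X_{\Kb}$ is birational to an abelian variety.
\end{proof}

\begin{example}
Separability is needed in Corollary \ref{gentype}. Let $p>2$, let $A$ be a traceless abelian surface, and let $H$ be very ample. For a general section $s$ of $H^p$, the cover $z^p=s$ has only singularities of type $A_{p-1}$. Its canonical bundle is the pullback of $H^{p-1}$, so its resolution is of general type. However, it is dominated by a Frobenius twist of $A$. It therefore has dense rational points over a finite extension of $K$. This agrees with Theorem \ref{main}, as the special set is the whole surface.
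\end{example}

We end with two consequences of the height bounds. The second contains the finiteness of integral points on the complement of an ample divisor. Voloch \cite{Vol95} obtained such finiteness in characteristic $p$ under ordinarity and Kodaira--Spencer hypotheses.

\begin{corollary}
Let $K$ be the function field of a curve over $k$ and let $A$ be traceless.
\begin{enumerate}
\item
Suppose that $\dim A\geq2$ and that $P\in A(K)$ generates a Zariski dense subgroup. Then the scheme-theoretic intersection of $nP$ with the zero section has degree $h_{\{0\}}(nP)=o(n^2)$ as $n\to\infty$.
\item
Let $D$ be an ample effective divisor on $A$ and let $s\geq0$. Then only finitely many $y\in A(K)\setminus D$ satisfy $N_D(y)\leq s$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) A proper coset contains at most one multiple of $P$. By Theorem \ref{ML}, a proper closed subset contains only finitely many. Now apply Theorem \ref{vojta}(i) to $Z=\{0\}$.

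(ii) Otherwise, by Theorem \ref{ML}, these points are dense in a coset of positive dimension which is not contained in $D$. After a finite extension of $K$, a translation and a change of $s$, we may assume that this coset is $A$. By \eqref{split} and Proposition \ref{excess}, they satisfy $h_D\leq ns+\delta h+O(1)$ outside a proper closed subset. Since $D$ is ample, taking $\delta$ small bounds their height there. This contradicts their density.
\end{proof}

\begin{thebibliography}{NWY07}

\bibitem[AV92]{AV92}
D. Abramovich and J. F. Voloch. Toward a proof of the Mordell--Lang conjecture in characteristic $p$. \emph{Internat. Math. Res. Notices} (1992), no. 5, 103--115.

\bibitem[BLR90]{BLR90}
S. Bosch, W. L\"utkebohmert and M. Raynaud. \emph{N\'eron Models}. Springer, 1990.

\bibitem[BV96]{BV96}
A. Buium and J. F. Voloch. Lang's conjecture in characteristic $p$: an explicit bound. \emph{Compositio Math.} 103 (1996), 1--6.

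\bibitem[Con06]{Con06}
B. Conrad. Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem. \emph{Enseign. Math.} 52 (2006), 37--108.

\bibitem[CZ13]{CZ13}
P. Corvaja and U. Zannier. Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields. \emph{J. Eur. Math. Soc.} 15 (2013), 1927--1942.

\bibitem[Gao]{Gao}
G. Gao. The geometric Bombieri--Lang conjecture for varieties of maximal Albanese dimension. Preprint, 2025.

\bibitem[GR18]{GR18}
H. Gillet and D. R\"ossler. Rational points of varieties with ample cotangent bundle over function fields. \emph{Math. Ann.} 371 (2018), 1137--1162.

\bibitem[Hru96]{Hru96}
E. Hrushovski. The Mordell--Lang conjecture for function fields. \emph{J. Amer. Math. Soc.} 9 (1996), 667--690.

\bibitem[Jou83]{Jou83}
J.-P. Jouanolou. \emph{Th\'eor\`emes de Bertini et applications}. Birkh\"auser, 1983.

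\bibitem[Kaw81]{Kaw81}
Y. Kawamata. Characterization of abelian varieties. \emph{Compositio Math.} 43 (1981), 253--276.

\bibitem[Lan86]{Lan86}
S. Lang. Hyperbolic and Diophantine analysis. \emph{Bull. Amer. Math. Soc.} 14 (1986), 159--205.

\bibitem[MFK94]{MFK94}
D. Mumford, J. Fogarty and F. Kirwan. \emph{Geometric Invariant Theory}, third edition. Springer, 1994.

\bibitem[Muk78]{Muk78}
S. Mukai. Semi-homogeneous vector bundles on an abelian variety. \emph{J. Math. Kyoto Univ.} 18 (1978), 239--272.

\bibitem[Mum70]{Mum70}
D. Mumford. \emph{Abelian Varieties}. Oxford University Press, 1970.

\bibitem[NWY07]{NWY07}
J. Noguchi, J. Winkelmann and K. Yamanoi. Degeneracy of holomorphic curves into algebraic varieties. \emph{J. Math. Pures Appl.} 88 (2007), 293--306.

\bibitem[PR04]{PR04}
R. Pink and D. R\"ossler. On $\psi$-invariant subvarieties of semiabelian varieties and the Manin--Mumford conjecture. \emph{J. Algebraic Geom.} 13 (2004), 771--798.

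\bibitem[R\"os13]{Ros13}
D. R\"ossler. On the Manin--Mumford and Mordell--Lang conjectures in positive characteristic. \emph{Algebra Number Theory} 7 (2013), 2039--2057.

\bibitem[Sam66]{Sam66}
P. Samuel. Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell. \emph{Publ. Math. IH\'ES} 29 (1966), 55--62.

\bibitem[SGA1]{SGA1}
A. Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental}. Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sil87]{Sil87}
J. H. Silverman. Arithmetic distance functions and height functions in Diophantine geometry. \emph{Math. Ann.} 279 (1987), 193--216.

\bibitem[Sil05]{Sil05}
J. H. Silverman. Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups. \emph{Monatsh. Math.} 145 (2005), 333--350.

\bibitem[Vol95]{Vol95}
J. F. Voloch. Diophantine approximation on abelian varieties in characteristic $p$. \emph{Amer. J. Math.} 117 (1995), 1089--1095.

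\bibitem[XY]{XY}
J. Xie and X. Yuan. The geometric Bombieri--Lang conjecture for ramified covers of abelian varieties. Preprint, 2023.

\bibitem[Yam04]{Yam04}
K. Yamanoi. Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties. \emph{Forum Math.} 16 (2004), 749--788.

\bibitem[Yan]{Yan}
S. Yang. Dynamical Mordell--Lang conjecture for totally inseparable liftings of Frobenius. arXiv, 2023.

\end{thebibliography}

\end{spacing}
\end{document}
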